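\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\parskip\smallskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\BB}{{\mathbb B}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cR}{{\mathcal R}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\spn}{span}

\begin{document}

\title[Multiplicities and the sums of squares conjecture]
{Multiplicities on the symmetric Fock space and the sums of squares conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove, in every dimension, Ebenfelt's conjecture on the ranks of Hermitian sums of squares which are divisible by $\|z\|^2$. As a consequence, we obtain the Huang--Ji--Yin gap conjecture for rational proper maps between balls. We also show that the least rank of a sum of squares $A(z,\bar z)\|z\|^2$ on $\CC^n$, where $A$ is not a sum of squares, has order $n^{5/3}$; the conjectured lower bound has order $n^{3/2}$. The proofs rest on a monotonicity and rigidity property of multiplicities attached to the completely positive map of the shift on the symmetric Fock space.
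\end{abstract}

\maketitle

\section*{Contents}
{\it
\quad Introduction
\begin{enumerate}
\item[1.] Multiplicities along generic flags
\item[2.] Monotonicity and rank inequalities
\item[3.] The sums of squares conjecture
\item[4.] Gaps for proper maps between balls
\item[5.] The least rank for indefinite quotients
\end{enumerate}
\quad References
}

\section*{Introduction}

In \cite{Fa}, Faran showed that a proper holomorphic map $\BB_m\to\BB_N$ between unit balls, holomorphic across the boundary, is equivalent to a linear embedding when $m<N<2m-1$. Huang \cite{Hu} reduced the required regularity by means of a lemma which says that a nonzero sum of squares on $\CC^n$ divisible by $\|z\|^2$ has at least $n$ terms. A second and a third interval of target dimensions in which no new maps appear were found by Huang, Ji, and Xu \cite{HJX} and by Huang, Ji, and Yin \cite{HJY}. The {\it gap conjecture} of Huang, Ji, and Yin (see \cite{HJY}) asserts that, for every $\kappa\geq1$, a rational proper map $\BB_m\to\BB_N$ with
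$$
\kappa m<N<(\kappa+1)m-\frac{\kappa(\kappa+1)}2
$$
takes its values in an affine subspace of dimension at most $\kappa m$. Ebenfelt \cite{Eb2}, using \cite{Eb1}, showed that this would follow from an algebraic statement extending Huang's lemma, the {\it sums of squares (SOS) conjecture}, which is recalled below.

Grundmeier and Halfpap Kacmarcik \cite{GH} treated the case of the SOS conjecture in which the quotient by $\|z\|^2$ is itself a sum of squares. For diagonal polynomials, the conjecture was verified by Brooks and Grundmeier \cite{BG} when $n=3$, and by Wang, Yue, and Zhou \cite{WYZ} when $n\leq6$. Gao and Ng \cite{GN1}, \cite{GN2} established gaps for both problems, in the predicted positions but in general shorter than predicted. To the best of our knowledge, which on this subject extends through 2025, both conjectures have remained open.

Our aim is to prove the two conjectures, and to find the true order of growth of the threshold in the SOS conjecture.

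We first fix some notation. For a polynomial $A(z,w)$ on $\CC^n\times\CC^n$, set
$$
F(A):=\spn\{A(\cdot,w):\ w\in\CC^n\},\qquad \rank A:=\dim F(A),
$$
and
$$
\Phi(A)(z,w):=(z_1w_1+\cdots+z_nw_n)A(z,w).
$$
Thus $\rank A$ is the rank of the coefficient matrix of $A$. We call $A$ {\it Hermitian} if $A(z,\bar z)$ is real. In this case $A(z,\bar z)=\sum\pm|f_a(z)|^2$ for some basis $\{f_a\}$ of $F(A)$, and $A$ is a {\it sum of squares} precisely when all the signs are positive. No homogeneity is assumed. For $n\geq2$, let $\kappa_0=\kappa_0(n)$ be the largest integer with $\kappa_0(\kappa_0+1)/2<n$, and put
$$
M_n(c):=\sum_{k=1}^n\min\{c,k\},\qquad
T(n):=M_n(\kappa_0+1)-1=(\kappa_0+1)n-\frac{\kappa_0(\kappa_0+1)}2-1.
$$
For integers $c\geq 0$, we have $M_n(c)\geq cn-\binom c2$, with equality if $c\leq n$. The SOS conjecture states that if $A$ is Hermitian and $\Phi(A)$ is a sum of squares of rank $R$, then
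$$
R\geq T(n)\qquad\text{or}\qquad M_n(\kappa)\leq R\leq\kappa n\ \text{ for some }\kappa\in\{0,\ldots,\kappa_0\}.
$$

The problem has an operator formulation. Let $B_1,\ldots,B_n$ be the shifts on the symmetric Fock space $F_s^2(H_n)$, and let $k_w$ be its kernel functions. A polynomial $A$ determines a finite rank operator $Y$ by $\langle Yk_w,k_z\rangle=A(z,\bar w)$. The ranks of $A$ and $Y$ agree, sums of squares correspond to positive operators, and $\Phi$ becomes the completely positive map $Y\mapsto\sum_jB_jYB_j^*$.

Maps of this type underlie Arveson's curvature invariant \cite{Ar} and its extension to polyballs by Popescu \cite{Po}. Popescu obtains the curvature as the limit of a family of graded multiplicities, which is monotone because the completely positive maps link each level to the next. He then shows that the extremal case, where the limit equals the rank of the defect, is rigid and forces freeness. Our argument, which concerns a single application of $\Phi$, resembles this scheme. The grading by degree is replaced by the chain of Fock spaces over a generic flag in $\CC^n$, and traces are replaced by ranks. The resulting multiplicities of $\Phi(A)$ are again monotone, in a suitable range, and a stationary step is again rigid: it forces the multiplicity to dominate the rank of the restriction of $A$. No theorem of \cite{Po} is needed in the proofs.

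In Section 1, we define the multiplicities. The tools there come from the theory of hyperplane restrictions of linear series \cite{Gr1}, \cite{Gr2}, which was applied to Hermitian forms in \cite{GLV}, \cite{GN1}, and \cite{GN2}. In Section 2, we prove the monotonicity theorem, which is the main new step. It implies the following extension of Huang's lemma, valid with no positivity assumption:
$$
\rank\Phi(A)\geq s(n+1-s),\qquad s:=\min\{\rank A,\lceil n/2\rceil\}.
$$
This is best possible for each value of $\rank A$ up to $n/2$.

In Section 3, we prove the SOS conjecture, in the stronger form that $R\geq T(n)$ whenever $A$ is not a sum of squares. In Section 4, we deduce the gap conjecture. The implication is due to Ebenfelt \cite{Eb2}; we include a short proof of it.

The threshold $T(n)$ is asymptotic to $\sqrt2\,n^{3/2}$. In Section 5, we show that it is far from optimal when $n$ is large. If $\cR(n)$ is the least rank of a sum of squares $\Phi(A)$, where $A$ is Hermitian and not a sum of squares, then
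$$
\tfrac16\,n^{5/3}\leq\cR(n)\leq3\,n^{5/3},\qquad n\geq2.
$$
We do not know whether $\cR(n)/n^{5/3}$ converges.

\section{Multiplicities along generic flags}

In this section, we attach a sequence of multiplicities to each finite dimensional space of polynomials, and we describe how two consecutive levels are related.

Set $E:=\CC^n$. If $U\subset E$ is a linear subspace, $\cP(U)$ denotes the polynomial functions on $U$, and $U^*$ the linear forms. A property holds for {\it generic} $U$ if it holds on a nonempty Zariski open subset of the Grassmannian. Since flag varieties are irreducible, a generic hyperplane in a generic subspace is generic, and so is a generic extension of a generic subspace.

Let $W\subset\cP(E)$ be a finite dimensional subspace. Define
$$
d_W(k):=\max_{\dim U=k}\dim W|_U,\qquad m_W(k):=d_W(k)-d_W(k-1),
$$
where $0\leq k\leq n$ and $1\leq k\leq n$, respectively. The maximum is attained for generic $U$. For $p\in\cP(U)$, we write
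$$
(W|_U:p):=\{f\in\cP(U):\ pf\in W|_U\}.
$$
If $0\neq\ell\in U^*$, the kernel of the restriction $W|_U\to W|_{\ker\ell}$ is $\ell\,(W|_U:\ell)$. Hence,
\begin{equation}\label{colon}
m_W(k)=\dim(W|_U:\ell)
\end{equation}
for generic $U$ of dimension $k$ and generic $\ell\in U^*$. The span of the products $xf$, where $x\in E^*$ and $f\in W$, is denoted by $E^*W$.

\begin{lemma}\label{growth}
Let $W\subset\cP(E)$ have finite dimension $c$.
\begin{enumerate}
\item[(i)] If $d_W(k)<c$, then $d_W(k+1)>d_W(k)$. In particular, $d_W(k)\geq\min\{c,k\}$.
\item[(ii)] $\dim E^*W\geq M_n(c)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $U$ with $\dim U=k$ and $\dim W|_U=d_W(k)<c$. Some nonzero $f\in W$ vanishes on $U$. If $f(v)\neq0$, then $\dim W|_{U+\CC v}>\dim W|_U$, which proves (i). Next, $((E^*W)|_U:\ell)$ contains $W|_U$. By \eqref{colon}, $m_{E^*W}(k)\geq d_W(k)\geq\min\{c,k\}$. Summing over $k$, we obtain (ii).
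\end{proof}

Part (ii) is a case of Macaulay's estimate. The differentiation argument in the next lemma is well known in the theory of generic initial ideals (see \cite{Gr2}).

\begin{lemma}\label{diff}
Let $\dim U=k+1\geq2$ and let $W\subset\cP(U)$ be finite dimensional. For generic $\ell\in U^*$, set $U_0:=\ker\ell$ and $C:=(W:\ell)|_{U_0}$. Then the following statements hold.
\begin{enumerate}
\item[(i)] $U_0^*C\subset W|_{U_0}$.
\item[(ii)] If $(W:\ell^2)\neq\{0\}$, then $\dim C\geq k$. Otherwise, the restriction $(W:\ell)\to C$ is bijective.
\end{enumerate}
In particular, $\dim C\geq\min\{\dim(W:\ell),k\}$.
\end{lemma}

\begin{proof}
Let $D$ bound the degrees of the elements of $W$. For $s\geq1$, the space $(W:\ell^s)$ is the kernel of the map $f\mapsto\ell^sf+W$, defined on the polynomials of degree at most $D$, and it is zero if $s>D$. These maps depend polynomially on $\ell$. On a nonempty Zariski open set of forms $\ell$, all of them have constant rank, so their kernels form holomorphic vector bundles. Fix $\ell$ in this set. Given $f\in(W:\ell^s)$ and $x\in U^*$, there is then a holomorphic curve $f_t$ such that
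\begin{equation}\label{curve}
f_0=f\quad\text{and}\quad(\ell+tx)^sf_t\in W\quad\text{for small }t\in\CC.
\end{equation}
When $s=1$, differentiation at $t=0$ gives $xf+\ell f_0'\in W$. Restricting to $U_0$, we obtain (i).

The kernel of $(W:\ell)\to C$ is $\ell\,(W:\ell^2)$. Assume that it is nonzero. Let $s\geq2$ be maximal with $(W:\ell^s)\neq\{0\}$, and choose $f\neq0$ in this space. By maximality, $f|_{U_0}\neq0$. Differentiating \eqref{curve} $s-1$ times at $t=0$, we find a polynomial $g$ with
$$
s!\,\ell x^{s-1}f+\ell^2g\in W.
$$
Therefore $(x^{s-1}f)|_{U_0}\in C$ for every $x\in U^*$. The powers $x^{s-1}|_{U_0}$ span all the forms of degree $s-1\geq1$ in $k$ variables. Consequently, $\dim C\geq k$.
\end{proof}

\section{Monotonicity and rank inequalities}

In this section, we prove the monotonicity theorem and use it to bound the rank of $\Phi(A)$ in terms of the rank of $A$. Given a nonzero polynomial $A$, we write, here and in Section 3,
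$$
F:=F(A),\qquad V:=F(\Phi(A)),\qquad r:=\dim F,\qquad R:=\dim V.
$$
The elements of $V$ vanish at the origin, so that $d_V(j)=\sum_{k=1}^jm_V(k)$ and $R=d_V(n)$. Setting $\ell_w(z):=\sum_jz_jw_j$, we have
\begin{equation}\label{family}
A(\cdot,w)|_U\in(V|_U:\ell_w|_U)
\end{equation}
for every subspace $U$ and every $w\in\CC^n$.

\begin{theorem}\label{monotone}
If $A\neq0$, then
\begin{equation}\label{step}
m_V(k)\geq\min\{d_F(k),\ k+1,\ m_V(k+1)+1\},\qquad1\leq k\leq n-1,
\end{equation}
and
\begin{equation}\label{tent}
m_V(k)\geq\min\{d_F(k),\ k+1,\ n-k+1\},\qquad1\leq k\leq n.
\end{equation}
\end{theorem}

\begin{proof}
Take a generic $U$ of dimension $k+1$ and a generic $\ell\in U^*$, so that $U_0:=\ker\ell$ is a generic subspace of dimension $k$. Set $C:=(V|_U:\ell)|_{U_0}$. Lemma \ref{diff} and relation \eqref{colon} give
$$
U_0^*C\subset V|_{U_0}\quad\text{and}\quad\dim C\geq\min\{m_V(k+1),k\}.
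$$
Keep $U_0$ and $C$ fixed. For $w$ in a dense subset of $\CC^n$, the space
$$
K_w:=(V|_{U_0}:\ell_w|_{U_0})
$$
has dimension $m_V(k)$. It contains $C$, which does not depend on $w$.

If $m_V(k)>\dim C$, then $m_V(k)\geq\min\{m_V(k+1),k\}+1$, and \eqref{step} holds. Otherwise, $K_w=C$ for all these $w$. In this case, \eqref{family} shows that $A(\cdot,w)|_{U_0}\in C$ for a dense set of points $w$. The corresponding polynomials $A(\cdot,w)$ span $F$. Hence $F|_{U_0}\subset C$ and $m_V(k)=\dim C\geq d_F(k)$. This proves \eqref{step}.

Relation \eqref{family}, with $U=E$, shows that $m_V(n)\geq1$. Since $d_F$ is nondecreasing, \eqref{tent} follows from \eqref{step} by descending induction on $k$.
\end{proof}

\begin{theorem}\label{rank}
For every nonzero polynomial $A$ on $\CC^n\times\CC^n$,
$$
\rank\Phi(A)\geq s(n+1-s),\qquad\text{where }\ s:=\min\{\rank A,\lceil n/2\rceil\}.
$$
For each $1\leq r\leq n/2$, equality holds for some $A$ of rank $r$.
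\end{theorem}

\begin{proof}
By \eqref{tent} and Lemma \ref{growth},
$$
R\geq\sum_{k=1}^n\min\{s,k,n-k+1\}=\sum_{j=1}^s(n-2j+2)=s(n+1-s).
$$
For the last assertion, write $z=(x,y,u)$ and $w=(\xi,\eta,\omega)$ in $\CC^r\times\CC^r\times\CC^{n-2r}$, and take $A:=x\cdot\eta$, where the dot is the standard bilinear pairing. Then
$$
\Phi(A)=(x\cdot\eta)(x\cdot\xi)+(x\cdot\eta)(y\cdot\eta)+(x\cdot\eta)(u\cdot\omega).
$$
The first term is quadratic in $x$ and the second is quadratic in $\eta$, so each has rank at most $\binom{r+1}2$. The third has rank at most $r(n-2r)$. These numbers add up to $r(n+1-r)$.
\end{proof}

The same inequality applies to the defect map $id-\Phi$.

\begin{corollary}
If $A\neq0$ and $s:=\min\{\rank A,\lceil(n+1)/2\rceil\}$, then
$$
\rank[A-\Phi(A)]\geq s(n+2-s).
$$
\end{corollary}

\begin{proof}
Homogenize $A$ separately in $z$ and $w$, using new variables $z_0$ and $w_0$. This preserves ranks and turns the factor $1-z\cdot w$ into $z_0w_0-z\cdot w$. Replace $w$ by $-w$ and apply Theorem \ref{rank} in dimension $n+1$.
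\end{proof}

\section{The sums of squares conjecture}

In this section, we combine Theorem \ref{monotone} with the positivity of $\Phi(A)$ and prove the SOS conjecture. We assume throughout that $n\geq2$.

\begin{lemma}\label{indefinite}
Let $A$ be Hermitian. Assume that $\Phi(A)$ is a sum of squares and that $A$ is not. Then
\begin{enumerate}
\item[(i)] $E^*F=E^*F_+$ for some proper subspace $F_+\subset F$;
\item[(ii)] $r\geq\kappa_0+2$;
\item[(iii)] $d_F(k)\geq\min\{r,k+1\}$ for $2\leq k\leq n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $A(z,\bar z)=\sum_a|f_a|^2-\sum_b|g_b|^2$, where the $f_a$ and the $g_b$ together form a basis of $F$. There is at least one $g_b$, so $F_+:=\spn\{f_a\}$ is a proper subspace. Let $\lambda$ be a linear functional on $\cP(E)$ which vanishes on $E^*F_+$. Applying $\lambda\otimes\bar\lambda$ to the sum of squares $\Phi(A)$, we get
$$
-\sum_{j,b}|\lambda(z_jg_b)|^2\geq0.
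$$
Thus $\lambda(z_jg_b)=0$ for all $j$ and $b$, which proves (i).

By (i) and Lemma \ref{growth},
$$
rn-\binom r2\leq\dim E^*F\leq(r-1)n.
$$
Hence $\binom r2\geq n>\binom{\kappa_0+1}2$, and (ii) follows. In particular, $r\geq3$.

In view of Lemma \ref{growth}, part (iii) reduces to $d_F(2)\geq3$. Suppose that this fails. Then $n\geq3$ and $d_F(2)=2<d_F(3)$. Write $F=pF_1$, where $p$ is the greatest common divisor of the elements of $F$. We have $d_{F_1}(k)=d_F(k)$ for $k\geq1$. Apply Lemma \ref{diff} to the restriction of $F_1$ to a generic subspace of dimension $3$. Since $m_{F_1}(3)\geq1$, we find that, for a generic plane $U_0$, there is a nonzero $c\in\cP(U_0)$ with $cU_0^*\subset F_1|_{U_0}$. Both spaces have dimension $2$, so they are equal.

The common zero set of $F_1$ has codimension at least $2$. It therefore meets a generic plane through the origin in finitely many points, and $c$ must be constant. Thus the elements of $F_1$ are linear forms on generic planes, and consequently $F_1\subset E^*$. It follows that $A(z,\bar z)=|p(z)|^2A_1(z,\bar z)$, where $A_1$ is a Hermitian form on $\CC^n$. Since $A(z,\bar z)\|z\|^2\geq0$, the form $A_1$ is positive semidefinite. This makes $A$ a sum of squares, which is a contradiction.
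\end{proof}

The following orthogonality relation is also basic in \cite{GN1} and \cite{GN2}.

\begin{lemma}\label{orth}
If $\Phi(A)$ is a sum of squares, then $d_V(k)+d_V(n-k)\leq R$ for $0\leq k\leq n$.
\end{lemma}

\begin{proof}
Write $\Phi(A)(z,\bar z)=\|P(z)\|^2$, where the components of $P:E\to\CC^R$ form a basis of $V$. Polarization gives $\langle P(z),P(w)\rangle=A(z,\bar w)\langle z,w\rangle$. Hence $\spn P(U)$ and $\spn P(U^\perp)$ are orthogonal for every subspace $U$. Their dimensions are $\dim V|_U$ and $\dim V|_{U^\perp}$. The map $U\mapsto U^\perp$ is a homeomorphism of Grassmannians, so we can choose $U$ such that both $U$ and $U^\perp$ are generic.
\end{proof}

\begin{theorem}\label{sos}
Let $A$ be a Hermitian polynomial such that $\Phi(A)$ is a sum of squares of rank $R$.
\begin{enumerate}
\item[(i)] If $A$ is a sum of squares of rank $r$, then $M_n(r)\leq R\leq rn$.
\item[(ii)] If $A$ is not a sum of squares, then $R\geq T(n)$.
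\end{enumerate}
Consequently, either $R\geq T(n)$, or $M_n(\kappa)\leq R\leq\kappa n$ for some $\kappa\in\{0,\ldots,\kappa_0\}$.
\end{theorem}

\begin{proof}
In case (i), which goes back to \cite{GH}, we have $V=E^*F$, and Lemma \ref{growth} applies. Since $M_n(r)>T(n)$ for $r>\kappa_0$, the last assertion follows from (i) and (ii).

To prove (ii), set
$$
s:=\min\{\kappa_0+2,\ \lfloor n/2\rfloor+1\}.
$$
Then $2\leq s\leq r$, by Lemma \ref{indefinite}. If $k\leq\lceil n/2\rceil$, then $n-k+1\geq s$. Therefore, \eqref{tent} and Lemma \ref{indefinite} imply
$$
m_V(1)\geq1\quad\text{and}\quad m_V(k)\geq\min\{s,k+1\}\quad\text{for }2\leq k\leq\lceil n/2\rceil.
$$
Summing, we obtain, for $1\leq j\leq\lceil n/2\rceil$,
$$
d_V(j)\geq js-(s-1)-\binom{s-2}2=js-1-\binom{s-1}2.
$$
Now Lemma \ref{orth}, with $k=\lfloor n/2\rfloor$, yields
\begin{equation}\label{main}
R\geq ns-2-(s-1)(s-2).
\end{equation}

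If $n\geq2\kappa_0+2$, then $s=\kappa_0+2$, and the right-hand side of \eqref{main} equals
$$
T(n)+\Big(n-\frac{\kappa_0(\kappa_0+1)}2-1\Big)\geq T(n).
$$
The condition $n\geq2\kappa_0+2$ holds when $\kappa_0\geq4$, because $n>\kappa_0(\kappa_0+1)/2$. It also holds for $n=6,8,9,10$. There remain the dimensions $2,3,4,5,7$. For $n=2,3,4,5$, we have $s=2,2,3,3$, and \eqref{main} gives the lower bounds $2,4,8,11$. These are exactly the values of $T(n)$.

Finally, let $n=7$, so that $T(7)=21$ and $r\geq5$. The estimates above give $d_V(3)\geq1+3+4=8$. By Lemma \ref{orth},
$$
m_V(5)+m_V(6)+m_V(7)=R-d_V(4)\geq d_V(3)\geq8.
$$
Suppose that $m_V(4)\leq4$. For $k\geq4$, both $d_F(k)$ and $k+1$ are at least $5$. Hence \eqref{step} gives, successively, $m_V(5)\leq3$, $m_V(6)\leq2$, and $m_V(7)\leq1$. This contradicts the last display. Thus $m_V(4)\geq5$, and $R\geq2d_V(3)+m_V(4)\geq21$.
\end{proof}

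We note that (ii) is sharp for $n=2$ and $n=4$. Indeed, split the variables into two groups of $n/2$, let $X$ and $Y$ be the corresponding squared norms, and take $A=X^2-XY+Y^2$. Then $\Phi(A)=X^3+Y^3$ has rank $2$ and $8$, respectively.

\section{Gaps for proper maps between balls}

In this section, we deduce the gap conjecture from Theorem \ref{sos}. The argument is a projective version of Ebenfelt's reduction \cite{Eb2}, in the language of orthogonal maps used in \cite{GN1}.

\begin{theorem}\label{gap}
Let $f:\BB_m\to\BB_N$ be a rational proper holomorphic map, and assume that
$$
\kappa m<N<(\kappa+1)m-\frac{\kappa(\kappa+1)}2
$$
for some integer $\kappa\geq1$. Then $f(\BB_m)$ lies in an affine subspace of dimension at most $\kappa m$. Equivalently, after composition with an automorphism of $\BB_N$, the map has the form $(g,0)$, where $g:\BB_m\to\BB_{\kappa m}$.
\end{theorem}

\begin{proof}
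Set $n:=m-1$. The hypothesis implies that $\kappa(\kappa+1)/2<n$. Thus $n\geq2$ and $\kappa\leq\kappa_0(n)$, and the upper bound on $N$ can be written in either of the forms
\begin{equation}\label{N}
N<M_m(\kappa+1),\qquad N-m<M_n(\kappa).
\end{equation}
Equip $\CC^{1+m}$ and $\CC^{1+N}$ with the Hermitian forms $[\cdot,\cdot]$ whose first square is negative and whose other squares are positive. Write $f$ in homogeneous coordinates as a map $P=(P_0,\ldots,P_N):\CC^{1+m}\to\CC^{1+N}$, whose components are forms of the same degree. Since $f$ is proper, $[P(z),P(z)]$ vanishes on the null cone. Hence
\begin{equation}\label{proper}
[P(z),P(w)]=A(z,\bar w)[z,w]
\end{equation}
for a Hermitian polynomial $A$. Let $W:=\spn\{P_0,\ldots,P_N\}$. We have to show that $\dim W\leq\kappa m+1$.

The null cone is a real hypersurface, so it lies in no proper complex subvariety. We can therefore choose a null vector $p$ such that $P_0(p)\neq0$ and Lemma \ref{diff} applies to $W$ and $\ell:=[\cdot,p]$. Hopf's lemma for $\|f\|^2$ shows that $b:=A(p,\bar p)\neq0$. Put $U_0:=\ker\ell$, which has dimension $m$, and
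$$
h:=\dim W|_{U_0}=\dim\spn P(U_0).
$$
Then $\dim W=h+\dim(W:\ell)$. By \eqref{proper}, $P(U_0)\subset P(p)^\perp$, and hence $h\leq N$.

Suppose that $\dim(W:\ell)\geq\kappa+1$. As $\kappa+1\leq m$, Lemmas \ref{diff} and \ref{growth} give $h\geq M_m(\kappa+1)$, contrary to \eqref{N}. Thus
\begin{equation}\label{top}
\dim(W:\ell)\leq\kappa.
\end{equation}

It remains to bound $h$. Write $U_0=\CC p\oplus D$. The form is positive definite on $D$, which we identify with $\CC^n$. Since $P(p)$ is a nonzero null vector, $P(p)^\perp/\CC P(p)$ is a Hilbert space of dimension $N-1$. For $z\in D$, let $G(z)$ be the class of $P(p+z)$ in this space. Then $G(0)=0$ and, by homogeneity, $\dim\spn G(D)=h-1$. Relation \eqref{proper} becomes
$$
\langle G(z),G(w)\rangle=B(z,\bar w)\langle z,w\rangle,\qquad B(z,\bar w):=A(p+z,\overline{p+w}).
$$
Let $L$ be the linear part of $G$. Comparing the terms linear in $\bar w$, and then those linear in $z$, we get
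$$
\langle G(z),Lw\rangle=B(z,0)\langle z,w\rangle,\qquad\langle Lz,Lw\rangle=b\langle z,w\rangle.
$$
Hence $b>0$, $L$ is injective, and the orthogonal projection of $G(z)$ onto $L(D)$ is $b^{-1}B(z,0)Lz$. The complementary component $G_2(z)$ takes values in a space of dimension $N-1-n=N-m$, and
$$
\|G_2(z)\|^2=\big(B(z,\bar z)-b^{-1}|B(z,0)|^2\big)\|z\|^2.
$$
By \eqref{N}, this sum of squares has rank less than $M_n(\kappa)\leq T(n)$. According to Theorem \ref{sos}, its rank is at most $(\kappa-1)n$. Consequently, $h-1\leq n+(\kappa-1)n=\kappa n$. Together with \eqref{top}, this gives
$$
\dim W\leq\kappa n+1+\kappa=\kappa m+1.
$$
The last assertion holds because the automorphisms of $\BB_N$ act transitively on its affine slices of a given dimension.
\end{proof}

\section{The least rank for indefinite quotients}

In this section, we find the order of growth of $\cR(n)$. The main point is to improve the bound $n\leq\binom r2$, obtained in the proof of Lemma \ref{indefinite}, to one of order $r^{3/2}$.

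\begin{lemma}\label{socle}
Let $F\subset\cP(E)$ have finite dimension $r$, and assume that $E^*F=E^*F_+$ for a proper subspace $F_+\subset F$. Then $n\leq4r^{3/2}$.
\end{lemma}

\begin{proof}
Let $Z$ be the kernel of the multiplication map $E^*\otimes F\to\cP(E)$. Choose a linear functional $\varphi$ on $F$ and $g\in F$ such that $\varphi(F_+)=\{0\}$ and $\varphi(g)=1$. For each $x\in E^*$, the hypothesis provides an element of $Z$ in $x\otimes g+E^*\otimes F_+$. Therefore,
\begin{equation}\label{onto}
(id\otimes\varphi)(Z)=E^*.
\end{equation}

Let $k$ be the least integer in $\{1,\ldots,n-1\}$ with $m_F(k+1)<k$, and set $k:=n$ if there is none. Since $d_F(1)\geq1$ and $m_F(j+1)\geq j$ for $1\leq j<k$, we have
$$
r\geq1+\binom k2\geq\frac{k^2}4.
$$
If $k=n$, we are done. Assume that $k<n$, and put $b:=m_F(k+1)\leq k-1$. It suffices to prove that $n\leq2kr$.

Consider a pair $U\subset U'$ of dimensions $k$ and $k+1$, with $U=\ker\ell$ and $\ell\in(U')^*$. Since $b<k$, Lemma \ref{diff} shows that, generically,
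\begin{equation}\label{simple}
(F|_{U'}:\ell^2)=\{0\}\quad\text{and}\quad\dim(F|_{U'}:\ell)=b.
\end{equation}
These conditions are constructible, so they hold on a nonempty Zariski open set of pairs. Fix $U$ such that they hold for $U'=U+\CC v$ whenever $v\in E$ is generic. Let $\mathcal N:=\{f\in F:\ f|_U=0\}$, and define
$$
D_v:\mathcal N\to\cP(U),\qquad D_vf:=(\partial_vf)|_U,\qquad v\in E.
$$
The map $D_v$ depends linearly on $v$. If $f\in\mathcal N$ and $f|_{U'}=\ell f_1$, then $D_vf=\ell(v)f_1|_U$. By \eqref{simple}, for generic $v$, the map $D_v$ has rank $b$ and its kernel consists of the elements of $F$ which vanish on $U+\CC v$. These subspaces cover a dense subset of $E$, and hence
\begin{equation}\label{inj}
\bigcap_{u\in E}\ker D_u=\{0\}.
\end{equation}

Fix a generic $v$, and set $U':=U+\CC v$ and $\mathcal N':=\ker D_v$. We use a perturbation argument familiar from spaces of matrices of bounded rank \cite{Fl}. Since the rank is constant near $v$, for any $f\in\mathcal N'$ and $u\in E$ there is a holomorphic curve $f_t\in\mathcal N$ with $f_0=f$ and $D_{v+tu}f_t=0$. Differentiation gives $D_uf\in D_v(\mathcal N)$. Thus $u\map;sto D_u|_{\mathcal N'}$ takes values in $\mathrm{Hom}(\mathcal N',D_v(\mathcal N))$, and its kernel $E_0\subset E$ has codimension at most $br$.

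Let $x_1,\ldots,x_{n-k-1}$ be a basis of the linear forms vanishing on $U'$. The elements of $Z$ of the form $\zeta=\sum_ax_a\otimes f_a$ make up a subspace $Z'$ of codimension at most $(k+1)r$ in $Z$. Take such a $\zeta$, so that $\sum_ax_af_a=0$. Differentiating this identity at the points of $U'$, we see that each $f_a$ vanishes on $U'$, that is, $f_a\in\mathcal N'$. Now apply $\partial_{u_0}\partial_u$, where $u_0\in E_0$ and $u\in E$, and restrict to $U$. This gives
$$
0=\sum_a\big(x_a(u_0)D_uf_a+x_a(u)D_{u_0}f_a\big)=D_u\Big(\sum_ax_a(u_0)f_a\Big).
$$
By \eqref{inj}, $\sum_ax_a(u_0)f_a=0$. Hence the linear form $(id\otimes\varphi)\zeta=\sum_a\varphi(f_a)x_a$ vanishes on $E_0$. It follows that $(id\otimes\varphi)(Z')$ has dimension at most $br$. Using \eqref{onto}, we conclude that $n\leq(k+1)r+br\leq2kr$.
\end{proof}

The quadrics in the next proof are similar to those used by McCullough \cite{Mc} to construct ideals with few generators and large projective dimension.

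\begin{theorem}\label{order}
For every $n\geq2$,
$$
\tfrac16\,n^{5/3}\leq\cR(n)\leq3\,n^{5/3}.
$$
The upper bound is attained by a polynomial $A$ of bidegree $(2,2)$ with exactly one negative square.
\end{theorem}

\begin{proof}
Assume that $A$ is Hermitian and that $\Phi(A)$ is a sum of squares while $A$ is not. Lemmas \ref{indefinite} and \ref{socle} give $\rank A\geq(n/4)^{2/3}$. Since $\lceil n/2\rceil\geq(n/4)^{2/3}$ as well, the number $s$ of Theorem \ref{rank} satisfies $s\geq(n/4)^{2/3}$ and $n+1-s>n/2$. Hence
$$
\rank\Phi(A)\geq\frac n2\Big(\frac n4\Big)^{2/3}\geq\frac{n^{5/3}}6.
$$

For the upper bound, set $t:=n^{1/3}$ and $e:=\lceil t\rceil$, so that $2\leq e\leq n$. Denote the first $e$ coordinates by $x_1,\ldots,x_e$. Divide the remaining ones into $J:=\lceil n/e\rceil-1$ nonempty groups $y_{j,1},\ldots,y_{j,e_j}$, with $e_j\leq e$. Let $\{f_a\}$ consist of the quadrics
$$
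x_ix_k\quad(i<k),\qquad x_i^2-x_1^2\quad(i\geq2),\qquad q_j:=\sum_{i=1}^{e_j}x_iy_{j,i}\quad(1\leq j\leq J),
$$
let $F_+$ be their span, and set $g:=x_1^2$. These quadrics, together with $g$, are linearly independent. Moreover,
$$
\dim F_+=\binom{e+1}2-1+J\leq\frac{t^2+3t}2+t^2\leq3t^2.
$$

We claim that $gE^*\subset E^*F_+$. Indeed, $gx_k=x_1(x_1x_k)$ for $k\geq2$, and
\begin{align*}
gx_1&=-x_1(x_2^2-x_1^2)+x_2(x_1x_2),\\
gy_{j,k}&=x_kq_j-y_{j,k}(x_k^2-x_1^2)-\sum_{i\leq e_j,\ i\neq k}y_{j,i}(x_ix_k).
\end{align*}
Let $u(z)$ be the column vector whose entries are the products $z_if_a(z)$. By the claim, $g(z)z=Cu(z)$ for a constant matrix $C$. Choose $\epsilon>0$ with $\epsilon\|C\|^2\leq1$, and set
$$
A(z,\bar z):=\sum_a|f_a(z)|^2-\epsilon|g(z)|^2.
$$
This polynomial has exactly one negative square. On the other hand,
$$
A(z,\bar z)\|z\|^2=\big\|(I-\epsilon C^*C)^{1/2}u(z)\big\|^2
$$
is a sum of at most $n\dim F_+\leq3n^{5/3}$ squares.
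\end{proof}

In particular, a sum of squares of rank less than $n^{5/3}/6$ which is divisible by $\|z\|^2$ has a quotient which is again a sum of squares, and the exponent $5/3$ cannot be increased.

\begin{thebibliography}{99}

\bibitem{Ar} W. Arveson, The curvature invariant of a Hilbert module over $\CC[z_1,\ldots,z_d]$, {\it J. Reine Angew. Math.} {\bf 522} (2000), 173--236.

\bibitem{BG} J. Brooks and D. Grundmeier, Sum of squares conjecture: the monomial case in $\CC^3$, {\it Math. Z.} {\bf 299} (2021), 919--940.

\bibitem{Eb1} P. Ebenfelt, Partial rigidity of degenerate CR embeddings into spheres, {\it Adv. Math.} {\bf 239} (2013), 72--96.

\bibitem{Eb2} P. Ebenfelt, On the HJY gap conjecture in CR geometry vs. the SOS conjecture for polynomials, {\it Contemp. Math.} {\bf 681} (2017), 125--135.

\bibitem{Fa} J. Faran, The linearity of proper holomorphic maps between balls in the low codimension case, {\it J. Differential Geom.} {\bf 24} (1986), 15--17.

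\bibitem{Fl} H. Flanders, On spaces of linear transformations with bounded rank, {\it J. London Math. Soc.} {\bf 37} (1962), 10--16.

\bibitem{GN1} Y. Gao and S.-C. Ng, A hyperplane restriction theorem for holomorphic mappings and its application for the gap conjecture, {\it Math. Ann.} {\bf 388} (2024).

\bibitem{GN2} Y. Gao and S.-C. Ng, On the rank of Hermitian polynomials and the SOS conjecture, {\it Int. Math. Res. Not. IMRN} (2023).

\bibitem{Gr1} M. Green, Restrictions of linear series to hyperplanes, and some results of Macaulay and Gotzmann, {\it Lecture Notes in Math.} {\bf 1389}, Springer, 1989, 76--86.

\bibitem{Gr2} M. Green, Generic initial ideals, in {\it Six lectures on commutative algebra}, Progr. Math. {\bf 166}, Birkh\"auser, 1998, 119--186.

\bibitem{GH} D. Grundmeier and J. Halfpap Kacmarcik, An application of Macaulay's estimate to sums of squares problems in several complex variables, {\it Proc. Amer. Math. Soc.} {\bf 143} (2015), 1411--1422.

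\bibitem{GLV} D. Grundmeier, J. Lebl, and L. Vivas, Bounding the rank of Hermitian forms and rigidity for CR mappings of hyperquadrics, {\it Math. Ann.} {\bf 358} (2014), 1059--1089.

\bibitem{Hu} X. Huang, On a linearity problem for proper holomorphic maps between balls in complex spaces of different dimensions, {\it J. Differential Geom.} {\bf 51} (1999), 13--33.

\bibitem{HJX} X. Huang, S. Ji, and D. Xu, A new gap phenomenon for proper holomorphic mappings from $B^n$ into $B^N$, {\it Math. Res. Lett.} {\bf 13} (2006), 515--529.

\bibitem{HJY} X. Huang, S. Ji, and W. Yin, On the third gap for proper holomorphic maps between balls, {\it Math. Ann.} {\bf 358} (2014), 115--142.

\bibitem{Mc} J. McCullough, A family of ideals with few generators in low degree and large projective dimension, {\it Proc. Amer. Math. Soc.} {\bf 139} (2011), 2017--2023.

\bibitem{Po} G. Popescu, Curvature invariant on noncommutative polyballs, {\it Adv. Math.} {\bf 279} (2015), 104--158.

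\bibitem{WYZ} Z. Wang, C. Yue, and X. Zhou, Macaulay representation of the prolongation matrix and the SOS conjecture, preprint, 2025.

\end{thebibliography}

\end{document}
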